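# Fröberg's conjecture and the strong Lefschetz property for $2^{n-1}$ or more general forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Fröberg's conjecture for $r\ge 2^{n-1}$ general forms of the same degree $d$ in $n$ variables, for all $n$ and $d$ and in every characteristic. We also prove that the quotient has the strong Lefschetz property. For any number of general forms of arbitrary degrees, the least being $d$, we prove the conjecture in all degrees up to $2d-\min\{n/2,\ 2+\sqrt{2d\ln d}\}$. The main tool is an inequality between the Hilbert functions of an ideal and of its square.

## 1. Introduction

Let $R=\Bbbk[x_1,\dots,x_n]$, where $n\ge2$ and $\Bbbk$ is an infinite field. Put $N_j=\dim R_j$, so $N_j=0$ for $j<0$. A graded artinian algebra $A$ has the *weak Lefschetz property* (WLP) if, for some linear form $\ell$, every map $\ell:A_{t-1}\to A_t$ has maximal rank. It has the *strong Lefschetz property* (SLP) if the same holds for all maps $\ell^s:A_{t-s}\to A_t$.

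Favacchio and Migliore [FM] decided the WLP for powers of the linear forms dual to a square grid in $\mathbb P^3$. Their paper continues a line of work, going back to Stanley [S] and Iarrobino [I], in which powers of linear forms serve as computable substitutes for general forms. These substitutes often fail to behave as expected [MMN, FM, BL]. We address the underlying questions: what is the Hilbert function of an ideal of general forms, and does its quotient have the Lefschetz properties? See [MN, §6] for the link between the two.

Throughout, $I=(f_1,\dots,f_r)$ is generated by general forms of degrees $1\le d=d_1\le\dots\le d_r$. Fröberg [F] conjectured in 1985 that the Hilbert series of $R/I$ is
$$\left[\frac{\prod_i(1-z^{d_i})}{(1-z)^n}\right],$$
where the brackets mean truncation at the first nonpositive coefficient. Put $\chi_t=N_t-\sum_iN_{t-d_i}$. Since $\chi_t/N_t$ is nonincreasing, in a degree $t<2d$ the conjecture says
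$$\dim(R/I)_t=\max\{0,\chi_t\}.\tag{1}$$

### Previous results

The conjecture is known for $r\le n$, for $n=2$ [F], for $n=3$ [An], and for $r=n+1$ in characteristic zero [S, W]. For forms of equal degree $d$, it is also known in the following degrees.

- Degree $d+1$, by Hochster and Laksov [HL].
- Degree $d+k$ under numerical conditions due to Aubry [Au], Migliore and Miró-Roig [MM], and Nenashev [N]. Nenashev's condition is $|r-N_{d+k}/N_k|\ge N_k$.
- Degree $d+2$ when $d>2$, and all degrees below $2d$ when $n$ is sufficiently large in terms of $d$. These are 2026 results of Boij, Dannetun and Lundqvist [BDL], who also treat degree $d+k<2d$ when $N_{d+k}\ge N_k^2$ and $k\le2100$.
- Degree $2d$ when $r\ge2^{n-1}$ and $\Bbbk=\mathbb C$, where the quotient vanishes, by Fröberg, Ottaviani and Shapiro [FOS].

Isolated pairs such as $(n,r)=(4,8)$ are accessible through fat points; see [BL]. To our knowledge, there was no $n\ge4$ for which the conjecture was known for all $r$ above a bound independent of $d$.

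### New results

**Theorem A.** *Suppose at least $2^{n-1}$ of the general forms $f_i$ have the least degree $d$. Then Fröberg's conjecture holds for $I$ in every degree, and $R/I$ has the strong Lefschetz property.*

Thus, for each $n$, the equal-degree conjecture holds for all $d$, apart from finitely many possible values of $r$. In four variables and characteristic zero, only $r=6,7$ are left. The grid ideals of [FM] have $a^2\ge9$ generators in four variables, and for $d\geq a$ they fail the WLP unless $a-1$ divides $d$. By Theorem A, the same number of general forms always gives the SLP.

The threshold is natural. If there are $r<2^{n-1}$ forms, all of large degree $d$, then $N_{2d}>rN_d$. The quotient then survives to degree $2d$, where the Koszul relations begin.

**Theorem B.** *Let $n$, $r$ and the degrees $d_i$ be arbitrary. Fröberg's conjecture holds in degree $t=d+k$, $k\geq0$, in each of the following cases:*

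1. *$k(k+n-1)\le d(d-1)$, which holds in particular if $t\le2d-n/2$;*
2. *$t\le 2d-2-\sqrt{2d\ln d}$;*
3. *$t\le2d-1$, all the degrees are equal, and $d$ is sufficiently large in terms of $n$.*

Part 2 extends the range known for all $n$ and $r$ from $d+2$ to $(2-o(1))d$. We do not settle the full conjecture: the method gives no new information on nonzero components of degree at least $2d$.

The central inequality holds for every ideal.

**Theorem C.** *For every homogeneous ideal $J\subseteq R$ and all integers $t>2k\ge0$,*
$$\dim(R/J^2)_t\le\max\{2^{n-1},\,N_t/N_k\}\cdot\dim(R/J)_k .$$

Hochster and Laksov, and later [Au, BDL], count parameters for the syzygies of $I$. We instead count parameters for the functionals $F$ that annihilate $I_t$. These are controlled by the square of the Gorenstein ideal $F^\perp$, through the tangent space computation of Iarrobino and Kanev [IK]. To estimate that square we use compressions from additive combinatorics (see [BoL]) and a discrete form of Knothe's coupling [K].

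All assertions about general forms amount to the nonvanishing of finitely many minors, so we may assume that $\Bbbk$ is algebraically closed. From now on $m=n-1$, and $N_u=\binom{u+m}{m}$ for real $u\ge0$.

## 2. A coupling of random monomials

Fix $s\in\{1,2,\dots,\infty\}$, with the convention $x_n^\infty=0$. Finite values of $s$ are needed only for the SLP.

For $0\le p\le m$, let $H_p$ be the Hilbert function of $\Bbbk[x_1,\dots,x_p,x_n]/(x_n^s)$, and put $b_u=H_m(u)$. If $s=\infty$, then $H_p(u)=\binom{u+p}{p}$, and we allow real $u\ge0$. If $s<\infty$, all degrees are understood to be integers. For $p\ge1$, the function $H_p$ is positive and nondecreasing on $u\geq 0$, and
$$H_p(u)-H_p(u-1)=H_{p-1}(u)\quad(u\ge1),\qquad H_p(u)\ge H_{p-1}(u)\quad(0\le u<1).\tag{2}$$

Let $k\ge0$ be an integer and let $t=2k+e$ with $e\ge1$ real. Call $(k,t)$ **admissible** if
$$k(m+1-2e)\le e(e-1).$$
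This is equivalent to $k(2t+m-1)\le t(t-1)$. With $d=t-k$, it is also equivalent to $k(k+m)\le d(d-1)$. Admissibility therefore holds when $k=0$ or $e\ge n/2$, and it persists when $k$ is decreased with $t$ fixed.

For $\mu>0$, $j\ge1$ and $u=2j+e$, direct expansion gives
$$\Big(1+\frac\mu u\Big)\Big(1+\frac\mu{u-1}\Big)\le1+\frac\mu j
\quad\Longleftrightarrow\quad j(\mu+1-2e)\le e(e-1).\tag{3}$$

**Lemma 2.1.**

(a) *If $N_t\ge2^mN_k$, then $(k,t)$ is admissible.*

(b) *If $(k,t)$ is admissible and $1\le p\le m$, then $H_p(2j+e)/H_p(j)$ is nonincreasing for $j=0,\dots,k$.*

*Proof.* (a) Suppose $(k,t)$ is not admissible. Then $j(m+1-2e)>e(e-1)$ for all $j\ge k$. Since $N_u/N_{u-1}=1+m/u$, (3) shows that $N_{2j+e}/N_j$ is strictly increasing for $j\ge k$. Its limit is $2^m$, so $N_t/N_k<2^m$.

(b) For $u\ge1$, write $H_p(u)/H_p(u-1)=1+\mu_u/u$. Then $\mu_u\ge0$. We claim that $\mu_u$ is at most $p$ and is nonincreasing in $u$. If $s=\infty$, then $\mu_u=p$.

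If $s<\infty$, let $P$ and $Q$ be the Hilbert functions of polynomial rings in $p+1$ and $p$ variables. We have $H_p(u)=P(u)-P(u-s)$, and $uP(u)=(u+p)P(u-1)$ for every integer $u$. Hence
$$uH_p(u)-(u+p)H_p(u-1)=-sQ(u-s),$$
and so
$$\mu_u=p-\frac{sQ(u-s)}{Q(u-s)+\dots+Q(u-1)}.$$
The fraction is zero for $u<s$. It is nondecreasing for $u\ge s$, because $Q(v+1)/Q(v)=1+(p-1)/(v+1)$ is nonincreasing for $v\ge0$. This proves the claim.

Now let $1\le j\le k$ and $u=2j+e$. Admissibility gives $j(\mu_j+1-2e)\le e(e-1)$. By the claim and (3),
$$\frac{H_p(u)}{H_p(u-2)}\le\Big(1+\frac{\mu_j}u\Big)\Big(1+\frac{\mu_j}{u-1}\Big)\le1+\frac{\mu_j}j=\frac{H_p(j)}{H_p(j-1)}.\qquad\square$$

For $w\in\mathbb N^m$, write $|w|=\sum w_l$ and $x^w=x_1^{w_1}\cdots x_m^{w_m}$. Put
$$M_u=\{w\in\mathbb N^m:0\le u-|w|<s\}.$$
For an integer $u$, the monomials $x^wx_n^{u-|w|}$ with $w\in M_u$ form a basis of $(R/(x_n^s))_u$. Thus $|M_u|=b_u$.

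**Lemma 2.2.** *Let $(k,t)$ be admissible. There is a random pair $(a,z)\in\mathbb N^m\times\mathbb N^m$ with the following properties.*

(a) *The vector $a$ is uniformly distributed on $M_k$, and $\Pr(z=w)\ge1/b_t$ for every $w\in M_t$.*

(b) *Always $z_1+\dots+z_l\ge2(a_1+\dots+a_l)$ for $1\le l\le m$.*

(c) *If $t$ is an integer, then always $k-|a|\le t-|z|$.*

*Proof.* Let $U_1,\dots,U_m$ be independent and uniform on $(0,1]$. Start with $k_m=k$ and $t_m=t$. For $p=m,\dots,1$, define
$$k_{p-1}=\min\{u\in\mathbb Z:\ u\ge0,\ H_p(u)\ge U_pH_p(k_p)\},$$
$$t_{p-1}=\min\{u\in t+\mathbb Z:\ u\ge0,\ H_p(u)\ge U_pH_p(t_p)\}.$$
Then $k_{p-1}\le k_p$ and $t_{p-1}\le t_p$. Set
$$a=(k_m-k_{m-1},\dots,k_1-k_0),\qquad z=(t_m-t_{m-1},\dots,t_1-t_0).$$

Given $t_m,\dots,t_p$, each $u\in t+\mathbb Z$ with $0\le u\le t_p$ occurs as $t_{p-1}$ with probability at least $H_{p-1}(u)/H_p(t_p)$, by (2). The product of these bounds telescopes. For $w\in M_t$ it gives
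$$\Pr(z=w)\ge H_0(t-|w|)/H_m(t)=1/b_t.$$
In the same way, $\Pr(a=w)\ge1/b_k$ for each of the $b_k$ elements of $M_k$. This proves (a).

Property (b) says that $t_p\le2k_p+e$ for all $p$. This holds for $p=m$. If it holds for $p\geq1$, then Lemma 2.1(b) gives
$$H_p(2k_{p-1}+e)\ge\frac{H_p(k_{p-1})}{H_p(k_p)}\,H_p(2k_p+e)\ge U_pH_p(t_p).$$
Since $2k_{p-1}+e\in t+\mathbb Z$, we get $t_{p-1}\le2k_{p-1}+e$.

Finally, if $t$ is an integer, then $k_p\le t_p$ implies $k_{p-1}\le t_{p-1}$ directly from the definitions. Hence $k_0\le t_0$, which is (c). $\square$

## 3. The square of an ideal

A monomial ideal is *strongly stable* if it is closed under replacing a factor $x_q$ of a monomial by $x_p$ with $p<q$. The following reduction works in every characteristic.

**Lemma 3.1.** *Fix an integer $t$ and a finite chain of homogeneous ideals $\mathfrak a_0\subseteq\mathfrak a_1\subseteq\cdots$ in a polynomial ring. There is a chain of strongly stable ideals $\mathfrak c_0\subseteq\mathfrak c_1\subseteq\cdots$ such that, for all $i$ and all $u\le t$,*
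$$\dim(\mathfrak c_i)_u=\dim(\mathfrak a_i)_u,\qquad\dim(\mathfrak c_i^2)_u\le\dim(\mathfrak a_i^2)_u.$$

*Proof.* We may add all forms of degree greater than $t$ to each ideal. Since $\operatorname{in}(\mathfrak a)^2\subseteq\operatorname{in}(\mathfrak a^2)$, we may then pass to initial ideals. We identify monomial ideals with their sets of monomials.

Fix $p<q$. The monomials are partitioned into strings $\{wx_p^{v-i}x_q^i:0\le i\le v\}$, where the monomial $w$ involves neither $x_p$ nor $x_q$. For a set $E$ of monomials, define $C(E)$ string by string: if $E$ has $c$ elements in a string, replace them by the elements with $i<c$. This operation preserves inclusions and the number of monomials in each degree.

Nonempty finite sets of integers satisfy $|X+Y|\ge|X|+|Y|-1$. Applying this to pairs of strings gives
$$C(E)\,C(E')\subseteq C(EE').$$
Taking $E'$ to be the set of all monomials shows that $C$ sends ideals to ideals. Taking $E=E'=\mathfrak a$ gives $C(\mathfrak a)^2\subseteq C(\mathfrak a^2)$.

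Apply these operations repeatedly, for varying $p<q$, to the whole chain at once. Give $x_l$ weight $l$. Each operation that changes the chain lowers the total weight of its monomials of degree at most $t$. The process therefore stops, and the resulting ideals are strongly stable. $\square$

**Lemma 3.2.** *Let $\mathfrak a$ be a strongly stable ideal in any number of variables, and let $x^a\in\mathfrak a$. If $z_1+\dots+z_l\ge2(a_1+\dots+a_l)$ for every $l$, then $x^z\in\mathfrak a^2$.*

*Proof.* The ideal $\mathfrak a^2$ is strongly stable and contains $x^{2a}$. Write $x^z$ as a product of variables with nondecreasing indices. By hypothesis, the product of its first $2|a|$ factors is obtained from $x^{2a}$ by lowering indices. $\square$

**Proof of Theorem C.** By Lemma 3.1, we may assume that $J$ is strongly stable. Choose a real $\tau\ge t$ with
$$N_\tau=\max\{2^mN_k,N_t\}.$$
The pair $(k,\tau)$ is admissible by Lemma 2.1(a). Let $(a,z)$ be given by Lemma 2.2 for this pair, with $s=\infty$.

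Let $Z$ be the set of $w\in\mathbb N^m$ with $|w|\le t$ and $x^wx_n^{t-|w|}\notin J^2$. If $z\in Z$, then $x^ax_n^{k-|a|}\notin J$. This follows from Lemma 3.2 in $R$, whose last partial-sum condition is $t\ge2k$. Therefore
$$\frac{\dim(R/J^2)_t}{N_\tau}\le\Pr(z\in Z)\le\Pr\big(x^ax_n^{k-|a|}\notin J\big)=\frac{\dim(R/J)_k}{N_k}.\qquad\square$$

We also need a version for chains of ideals. Put $S=\Bbbk[x_1,\dots,x_m]=R/(x_n)$.

**Proposition 3.3.** *Let $(k,t)$ be an admissible pair of integers, and let $s$ be arbitrary. Let $\mathfrak a_j$, for $0\le j<\min\{s,t+1\}$, be an increasing chain of homogeneous ideals of $S$. Then*
$$\frac1{b_t}\sum_j\dim(S/\mathfrak a_j^2)_{t-j}\le\frac1{b_k}\sum_j\dim(S/\mathfrak a_j)_{k-j}.$$

*Proof.* By Lemma 3.1, we may assume that the ideals are strongly stable. The two sums are the cardinalities of
$$Z=\{w\in M_t:x^w\notin\mathfrak a_{t-|w|}^2\},\qquad X=\{w\in M_k:x^w\notin\mathfrak a_{k-|w|}\}.$$
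Take $(a,z)$ from Lemma 2.2, and suppose $z\in Z$. By Lemmas 2.2(b) and 3.2, $x^a\notin\mathfrak a_{t-|z|}$. By Lemma 2.2(c), this ideal contains $\mathfrak a_{k-|a|}$. Hence $a\in X$, and
$$|Z|/b_t\le\Pr(z\in Z)\le\Pr(a\in X)=|X|/b_k.\qquad\square$$

## 4. General forms

Fix $s$ and an integer $t\ge d$. Put $B=R/(x_n^s)$. Generators of degree greater than $t$ do not affect $I_t$, so we omit them when working in degree $t$.

Regard $F\in B_t^*$ as a functional on $R_t$. Define the ideal $J=F^\perp\subseteq R$ by
$$J_i=\{g\in R_i:F(gR_{t-i})=0\}\quad(i\le t),\qquad J_i=R_i\quad(i>t).$$
It contains $x_n^s$. The number $h_i=\dim(R/J)_i$ is the rank of the pairing $(g,g')\mapsto F(gg')$ on $R_i\times R_{t-i}$. Consequently
$$h_i=h_{t-i}.\tag{4}$$
More generally, for $i+j\le t$ consider the pairing
$$R_i\times R_{t-j-i}\to\Bbbk,\qquad(g,g')\mapsto F(x_n^jgg').\tag{5}$$
Its left and right kernels are the corresponding components of $J:x_n^j$.

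Partition $B_t^*$ into finitely many nonempty locally closed *strata* $\Sigma$, according to the ranks of all the pairings (5). Each $h_i$ has a constant value $h_i(\Sigma)$ on $\Sigma$.

**Lemma 4.1.** *For general $f_1,\dots,f_r$,*
$$\dim(B/IB)_t\le\max_\Sigma\Big(\dim\Sigma-\sum_ih_{t-d_i}(\Sigma)\Big).\tag{6}$$
*In particular, suppose that for every $\Sigma$ and every $i$,*
$$\frac{\dim\Sigma}{b_t}\le\frac{h_{t-d_i}(\Sigma)}{b_{t-d_i}}.\tag{7}$$
*Then $\dim(B/IB)_t=\max\{0,\ b_t-\sum_ib_{t-d_i}\}$.*

*Proof.* Put $\mathcal P=\prod_iR_{d_i}$ and
$$V=\{(F,f)\in B_t^*\times\mathcal P:\ f_i\in F^\perp\text{ for all }i\}.$$
The fiber over $f\in\mathcal P$ is the vector space $(B/(f)B)_t^*$. Thus $\dim V\ge\dim\mathcal P+\dim(B/IB)_t$.

The fiber over $F\in\Sigma$ is a linear subspace of $\mathcal P$ of codimension $\sum_ih_{d_i}(\Sigma)$. By (4), this codimension is $\sum_ih_{t-d_i}(\Sigma)$. Comparing the two projections proves (6).

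Assume (7), and put $\zeta=\dim\Sigma/b_t\in[0,1]$. Then
$$\dim\Sigma-\sum_ih_{t-d_i}(\Sigma)\le\zeta\Big(b_t-\sum_ib_{t-d_i}\Big)\le\max\Big\{0,\ b_t-\sum_ib_{t-d_i}\Big\}.$$
The matching lower bound on $\dim(B/IB)_t$ holds because $(IB)_t$ is an image of $\bigoplus_iB_{t-d_i}$. $\square$

**Lemma 4.2.** *Every stratum $\Sigma$ contains a point $F$ with the following properties. Put $J=F^\perp$, and let $\mathfrak a_j$ be the image of $J:x_n^j$ in $S$. Then*
$$\dim\Sigma\le\dim(R/J^2)_t,\tag{8}$$
*and, for $0\le k\le t$,*
$$\dim\Sigma\le\sum_{0\le j<s}\dim(S/\mathfrak a_j^2)_{t-j},\qquad h_k(\Sigma)=\sum_{0\le j<s}\dim(S/\mathfrak a_j)_{k-j}.\tag{9}$$

*Proof.* Choose $F$ on a component of $\Sigma$ of largest dimension, so that $\dim\Sigma\le\dim T_F\Sigma$. Let $G\in T_F\Sigma\subseteq B_t^*$.

Suppose a pairing (5) has rank $h$ on $\Sigma$. Choose bases in which its matrix at $F$ is $\left(\begin{smallmatrix}1_h&0\\0&0\end{smallmatrix}\right)$. Its minors of size $h+1$ vanish on $\Sigma$, so their differentials at $F$ vanish on $G$. This says that the lower right block of the corresponding matrix for $G$ is zero. Hence $G(x_n^jgg')=0$ whenever $g,g'\in J:x_n^j$ have degrees adding up to $t-j$. It follows that $\dim\Sigma\le\dim E_t$, where
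$$E=R\Big/\Big((x_n^s)+\sum_{j=0}^tx_n^j(J:x_n^j)^2\Big).$$

The term $j=0$ gives (8). The module $x_n^jE/x_n^{j+1}E$ is a quotient of $(S/\mathfrak a_j^2)(-j)$ for $j\le t$, and it vanishes for $j\ge s$. This gives the inequality in (9). For $D=R/J$ we have $x_n^jD/x_n^{j+1}D\cong(S/\mathfrak a_j)(-j)$ and $x_n^sD=0$, which gives the equality. $\square$

**Theorem 4.3.** *If $(t-d,t)$ is admissible, then for every $s$,*
$$\dim\big(R/(I,x_n^s)\big)_t=\max\{0,\ \chi_t-\chi_{t-s}\},$$
*where $\chi_{t-s}=0$ if $s>t$.*

*Proof.* Each pair $(t-d_i,t)$ is admissible. Proposition 3.3 and (9) therefore give (7). Apply Lemma 4.1, noting that $b_t-\sum_ib_{t-d_i}=\chi_t-\chi_{t-s}$. $\square$

The hypothesis of **Theorem B(1)** forces $k<d$ and says that $(k,d+k)$ is admissible. So the case $s=\infty$ proves that statement.

**Proof of Theorem A.** Formula (1) is trivial for $t<d$. Let $d\le t\le2d-1$ and $k=t-d$, so that $t\ge2k+1$.

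If $N_t\ge2^mN_k$, then $(k,t)$ is admissible by Lemma 2.1(a), and (1) follows from Theorem 4.3.

If $N_t<2^mN_k$, take $s=\infty$. By (8) and Theorem C, every stratum satisfies $\dim\Sigma\le2^mh_k(\Sigma)$. At least $2^m$ generators have degree $d$, so (6) gives $(R/I)_t=0$. Also $\chi_t<0$, so (1) holds again.

Finally,
$$\frac{N_{2d-1}}{N_{d-1}}=\prod_{l=1}^m\frac{2d-1+l}{d-1+l}\le2^m.$$
Thus $\chi_{2d-1}\le0$. Both $R/I$ and the conjectured series vanish from degree $2d-1$ on. This proves Fröberg's conjecture for $I$.

For the SLP, put $A=R/I$ and consider $x_n^s:A_{t-s}\to A_t$, where $1\le s\le t$. This map is injective if $t<d$ and surjective if $A_t=0$. In the remaining case $d\le t<2d$, and both $A_t$ and $A_{t-s}$ are nonzero. Hence
$$\dim A_t=\chi_t>0,\qquad\dim A_{t-s}=\chi_{t-s}.$$
In particular $N_t>2^mN_{t-d}$, so $(t-d,t)$ is admissible. By Theorem 4.3, the cokernel has dimension $\max\{0,\dim A_t-\dim A_{t-s}\}$. The map therefore has maximal rank.

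Only finitely many pairs $(s,t)$ occur in the remaining case, so general forms satisfy all these conditions at once. $\square$

For the weak Lefschetz property, half as many forms suffice. The passage from $n-1$ to $n$ variables is as in [MMN].

**Corollary 4.4.** *If $n\ge3$ and at least $2^{n-2}$ of the general forms have degree $d$, then multiplication by $x_n$ on $R/I$ has maximal rank in every degree.*

*Proof.* Apply Theorem A to the images $\bar f_i\in S$. If $(S/(\bar f))_t=0$, then multiplication by $x_n$ is onto $(R/I)_t$. Otherwise, formula (1) for $S$ shows that the $\bar f_i$ have no syzygy of total degree $t$. An equation $x_ng=\sum g_if_i$ of degree $t$ then forces $x_n\mid g_i$ for all $i$. Hence $g\in I$, and the map is injective. $\square$

## 5. The remaining parts of Theorem B

In this section $s=\infty$. We use two classical results.

- **Macaulay's theorem** [E, Theorem 5.10]. If a homogeneous ideal $J$ satisfies $\dim(R/J)_k=\binom{k+y}{k}$, with $k\ge1$ and $y\ge0$ real, then $\dim(R/J)_{k+1}\le\binom{k+1+y}{k+1}$.
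- **Harris's inequality** [H]. If two events are increasing in the same finite family of independent real random variables, then the probability of their intersection is at least the product of their probabilities.

**Lemma 5.1.** *Let $J\subseteq R$ be a homogeneous ideal, and put $\alpha_i=\dim J_i/N_i$. Then*

(a) *$\dim(J^2)_t/N_t\ge\alpha_i\alpha_{t-i}$ for $0\le i\le t$;*

(b) *$\alpha_{k+1}\ge\alpha_k+\dfrac{\alpha_k(1-\alpha_k)}{k(k+1)}$ for $k\ge1$.*

*Proof.* (a) By Lemma 3.1, we may assume that $J$ is strongly stable. Take independent uniform variables $U_1,\dots,U_m,V_1,\dots,V_t$ on $[0,1]$, and put
$$\xi_j=x_{1+\#\{l\,:\,U_l<V_j\}}.$$
Monomials of degree $i$ correspond to interleavings of $i$ of the $V$'s with the $U$'s, and all interleavings are equally likely. So the product of any $i$ specified $\xi_j$ is a uniformly distributed monomial of degree $i$.

By strong stability, the events $\xi_1\cdots\xi_i\in J$ and $\xi_{i+1}\cdots\xi_t\in J$ are increasing in the variables $U_l$ and $-V_j$. When both occur, $\xi_1\cdots\xi_t\in J^2$. Harris's inequality gives (a).

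(b) The case $\alpha_k=1$ is clear. Otherwise write $\dim(R/J)_k=\binom{k+y}{k}$ with $0\le y\le m$. Then
$$1-\alpha_k=\prod_{j=1}^k\Big(1-\frac{m-y}{m+j}\Big)\ge1-\frac{k(m-y)}n,$$
so $m-y\ge n\alpha_k/k$. By Macaulay's theorem and the inequality $k+n\le n(k+1)$,
$$1-\alpha_{k+1}\le(1-\alpha_k)\Big(1-\frac{m-y}{k+n}\Big)\le(1-\alpha_k)\Big(1-\frac{\alpha_k}{k(k+1)}\Big).\qquad\square$$

**Lemma 5.2.** *Let $F\in R_t^*$ and $J=F^\perp$. If $k\ge1$ and $N_{t-k-1}\ge(k+1)^2N_{k+1}$, then*
$$\dim(R/J^2)_t/N_t\le h_k/N_k.$$

*Proof.* Put $\rho=h_k/N_k=1-\alpha_k$, $\gamma=1/(k(k+1))$ and $\eta=N_{k+1}/N_{t-k-1}$. The hypothesis gives $\eta(1+\gamma)\le\gamma$. By Lemma 5.1(b) and the symmetry (4),
$$\alpha_{k+1}\ge\alpha_k(1+\gamma\rho),\qquad1-\alpha_{t-k-1}=\eta(1-\alpha_{k+1})\le\eta\rho.$$
Lemma 5.1(a) now gives
$$\dim(J^2)_t/N_t\ge\alpha_k(1+\gamma\rho)(1-\eta\rho)\ge\alpha_k.\qquad\square$$

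**Proof of Theorem B(2).** Put $e=d-k$, so that $2+\sqrt{2d\ln d}\le e\le d$. If $e\ge n/2$, part 1 applies. Otherwise $m\ge2e$. Using $1+2x\ge\exp(x)$ on $[0,1]$, we get
$$\frac{N_{t-k-1}}{N_{k+1}}=\prod_{j=k+2}^{d-1}\Big(1+\frac mj\Big)\ge\Big(1+\frac{2e}d\Big)^{e-2}\ge\exp\Big(\frac{e(e-2)}d\Big)\ge d^2\ge(k+1)^2.$$
The hypothesis of Lemma 5.2 persists when $k$ is decreased with $t$ fixed. Together with (8), that lemma proves (7) whenever $t-d_i\ge1$.

If $t-d_i=0$, then (7) is immediate, because $h_0(\Sigma)=1$ unless $\Sigma=\{0\}$. Lemma 4.1 completes the proof. $\square$

**Proof of Theorem B(3).** By part 1 and Theorem A, we may assume $m\ge2$ and $r\le2^m-1$. It suffices to show that the $f_i$ have no syzygy of total degree $t=2d-1$, since they then have none of lower degree.

Put $k=d-1$. Let $F\in R_t^*$, $J=F^\perp$ and $c=\dim J_k$. We claim that, for $d$ large in terms of $n$,
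$$\dim(J^2)_t\ge rc.\tag{10}$$
Given the claim, (6) and (8) yield
$$\dim(R/I)_t\le N_t-rc-r(N_k-c)=N_t-rN_k,$$
as required.

The claim is trivial if $c=0$. If $0<rc\le N_d-N_k$, choose $0\ne g\in J_k$. Then $(J^2)_t\supseteq gJ_d$, and by (4) this space has dimension $N_d-N_k+c\ge rc$.

We may therefore assume
$$c>2^{-m}(N_d-N_k)=2^{-m}\binom{d+m-1}{m-1}.\tag{11}$$
The rest of the argument uses only (11), so by Lemma 3.1 we may assume that $J$ is strongly stable.

Put $L=m2^{m+1}$ and fix $j\le m$. Consider the monomials $w\in J_k$ not divisible by $x_j$. At most $c/L$ of them are divisible by $x_n^L$, because the sets $\{w(x_j/x_n)^i:0\le i<L\}$ are then disjoint subsets of $J_k$. At most $L\binom{k+m-2}{m-2}=O(d^{m-2})$ of them are not divisible by $x_n^L$. By (11), this second number is also at most $c/L$ when $d$ is large.

Summing over $j$, at least $c-2mc/L=(1-2^{-m})c$ monomials $x_1^{a_1}\cdots x_n^{a_n}\in J_k$ have $a_1,\dots,a_m\ge1$. For each of them and each $\varepsilon\in\{0,1\}^m$, there is a monomial of degree $2k+1$ whose exponents satisfy
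$$z_1+\dots+z_l=2(a_1+\dots+a_l)+\varepsilon_l\qquad(1\le l\le m).$$
These monomials are distinct, and they lie in $J^2$ by Lemma 3.2. Hence $\dim(J^2)_t\ge(2^m-1)c\ge rc$, which proves (10). $\square$

## References

[An] D. Anick, *Thin algebras of embedding dimension three*, J. Algebra 100 (1986).

[Au] M. Aubry, *Série de Hilbert d'une algèbre de polynômes quotient*, J. Algebra 176 (1995).

[BDL] M. Boij, E. Dannetun and S. Lundqvist, *Independence of generic forms and the Fröberg conjecture*, arXiv:2605.03872.

[BL] M. Boij and S. Lundqvist, *On the Hilbert series of ideals generated by powers of general linear forms*, arXiv:2608.22823.

[BoL] B. Bollobás and I. Leader, *Sums in the grid*, Discrete Math. 162 (1996).

[E] S. Eliahou, *Wilf's conjecture and Macaulay's theorem*, J. Eur. Math. Soc. 20 (2018).

[F] R. Fröberg, *An inequality for Hilbert series of graded algebras*, Math. Scand. 56 (1985).

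[FM] G. Favacchio and J. Migliore, *On the Weak Lefschetz Property for certain ideals generated by powers of linear forms*, arXiv:2406.09571.

[FOS] R. Fröberg, G. Ottaviani and B. Shapiro, *On the Waring problem for polynomial rings*, Proc. Natl. Acad. Sci. USA 109 (2012).

[H] T. E. Harris, *A lower bound for the critical probability in a certain percolation process*, Proc. Cambridge Philos. Soc. 56 (1960).

[HL] M. Hochster and D. Laksov, *The linear syzygies of generic forms*, Comm. Algebra 15 (1987).

[I] A. Iarrobino, *Inverse system of a symbolic power III: thin algebras and fat points*, Compositio Math. 108 (1997).

[IK] A. Iarrobino and V. Kanev, *Power Sums, Gorenstein Algebras, and Determinantal Loci*, Lecture Notes in Math. 1721, Springer, 1999.

[K] H. Knothe, *Contributions to the theory of convex bodies*, Michigan Math. J. 4 (1957).

[MM] J. Migliore and R. M. Miró-Roig, *Ideals of general forms and the ubiquity of the weak Lefschetz property*, J. Pure Appl. Algebra 182 (2003).

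[MMN] J. Migliore, R. M. Miró-Roig and U. Nagel, *On the weak Lefschetz property for powers of linear forms*, Algebra Number Theory 6 (2012).

[MN] J. Migliore and U. Nagel, *A tour of the weak and strong Lefschetz properties*, J. Commut. Algebra 5 (2013).

[N] G. Nenashev, *A note on Fröberg's conjecture for forms of equal degrees*, C. R. Math. Acad. Sci. Paris 355 (2017).

[S] R. Stanley, *Weyl groups, the hard Lefschetz theorem, and the Sperner property*, SIAM J. Algebraic Discrete Methods 1 (1980).

[W] J. Watanabe, *The Dilworth number of Artinian rings and finite posets with rank function*, Adv. Stud. Pure Math. 11 (1987).
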